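\documentclass[12pt]{article}
\usepackage[fleqn]{amsmath}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\DeclareMathOperator{\ess}{ess}

\begin{document}

\title{The Dynamical Manin--Mumford Problem for Products of H\'enon Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the dynamical Manin--Mumford problem for products of any number of complex plane polynomial automorphisms of H\'enon type. A subvariety of any dimension contains a Zariski dense set of periodic points exactly when it is built from periodic points, fixed curves of reversing involutions, and conjugacies between iterates of the factors. Over the algebraic numbers, we prove the same classification for points of small canonical height.
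\end{abstract}

\section{Overview}

In this paper, we classify the subvarieties that contain a Zariski dense set of periodic points for a product of plane polynomial automorphisms with positive entropy. We show that every such subvariety is explained by conjugacies between iterates of the factors and by time-reversal symmetries of single factors. Throughout, subvarieties are closed and irreducible.

A polynomial automorphism \(f\) of \(\A^2\) is of H\'enon type if its dynamical degree \(\lim(\deg f^m)^{1/m}\) is greater than one. Given two such maps \(f\) and \(g\), a \emph{link} from \(f\) to \(g\) is a polynomial automorphism \(\sigma\) such that
\[\sigma f^a\sigma^{-1}=g^b\]
for some non-zero integers \(a\) and \(b\). A \emph{mirror} of \(f\) is an irreducible curve fixed pointwise by a polynomial involution \(\iota\) such that \(\iota f^a\iota=f^{-a}\) for some \(a\geq1\). Links can be composed and inverted, and they preserve periodic points and mirrors. Every mirror contains infinitely many periodic points. (See \cite{df}, Proposition 7.1.)

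\textbf{Definition.} Let \(f_1,\dots,f_n\) be of H\'enon type, and let \(F=(f_1,\dots,f_n)\) act on \((\A^2)^n\). A subvariety will be called \emph{special} if, after a permutation of the factors, it is a product of subvarieties of the form
\[\{(y,\sigma_2(y),\dots,\sigma_\ell(y))\mid y\in Z\}\subseteq(\A^2)^\ell,\qquad \ell\geq1.\]
Here the \(\ell\) factors carry maps \(f_{i_1},\dots,f_{i_\ell}\), each \(\sigma_j\) is a link from \(f_{i_1}\) to \(f_{i_j}\), and \(Z\) is a periodic point of \(f_{i_1}\), a mirror of \(f_{i_1}\), or \(\A^2\).

\begin{theorem}
Let \(f_1,\dots,f_n\) be complex polynomial automorphisms of H\'enon type, and let \(V\) be a subvariety of \((\A^2_\C)^n\). Then the following are equivalent:
\begin{description}
\item[1)] The periodic points of \(F\) on \(V\) are Zariski dense in \(V\); and
\item[2)] \(V\) is special.
\end{description}
\end{theorem}

Dujardin and Favre \cite{df} conjectured the case \(n=1\), and Gauthier and Zhang \cite{gz} recently proved it. Our proof does not use that case, but we claim no novelty for it. The problem for products is raised in the introduction of \cite{df}, where the diagonal of \(\A^2\times\A^2\) is treated over number fields and, under a condition on the Jacobian, over \(\C\). As far as we know, the problem was open in general even for curves in \(\A^2\times\A^2\). The analogue for products of rational maps of \(\PP^1\) is due to Ghioca, Nguyen, and Ye \cite{gny}. (See \cite{jy} for a uniform version.)

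Over \(\Qb\), periodic points can be replaced by small points. We conjugate each \(f_i\) to a composition of H\'enon maps, and we write \(\hat h\) for the sum of the canonical heights of the factors. (See \S2.1 and \S2.4 below.)

\begin{theorem}
Let \(f_1,\dots,f_n\) be compositions of H\'enon maps over \(\Qb\), and let \(V\) be a subvariety of \((\A^2_{\Qb})^n\). Then the following are equivalent:
\begin{description}
\item[1)] For every \(\epsilon>0\), the set \(\{x\in V(\Qb)\mid\hat h(x)\leq\epsilon\}\) is Zariski dense in \(V\); and
\item[2)] \(V\) is special.
\end{description}
\end{theorem}

Applied to subvarieties of the diagonal, Theorem 1.1 decides when two maps have infinitely many periodic points in common.

\begin{theorem}
Two complex polynomial automorphisms \(f\) and \(g\) of H\'enon type have infinitely many common periodic points if and only if one of the following holds:
\begin{description}
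\item[1)] \(f^a=g^b\) for some non-zero integers \(a\) and \(b\); or
\item[2)] Some link from \(f\) to \(g\) fixes a mirror of \(f\) pointwise.
\end{description}
\end{theorem}

Conjecture 3 of \cite{df} predicts that infinitely many common periodic points force (1). This is proved there when the Jacobian of \(f\) has modulus different from one. (See \cite{az} for uniform bounds in families.) Theorem 1.3 proves the conjecture whenever \(f\) has no mirror, and so whenever the Jacobian of \(f\) is not a root of unity. In the presence of a mirror, (2) can hold without (1). (See \S6 below.)

\textbf{Remark on the method.} One step of our proof has a parallel in the work of Reschke \cite{res} on distinguished line bundles for projective surface automorphisms. There, averaging a semi-positive curvature form under the automorphism and its inverse gives a current \(aT_++bT_-\), whose square is a multiple of one fixed measure whatever the weights \(a\) and \(b\) are. For H\'enon maps, the corresponding metrized line bundle was built by Kawaguchi \cite{kaw} and Lee \cite{lee}. All of its pull-backs by iterates have the same small points, so the independence of the weights persists on any subvariety with dense small points: every mixed product of Green currents there is a multiple of a single measure. For plane curves this observation is in \cite{df}.

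A non-special subvariety then contains many disks on which two Green currents are comparable. We expand these disks by iteration and apply equidistribution a second time, on \(\A^2\times\A^2\). This produces too many local symmetries of a slice of a Julia set. We exclude them by a rescaling argument modeled on Levin's \cite{lev}, together with a theorem of Cantat and Dujardin \cite{cd}.

The paper proceeds as follows: in \S2, we collect background material; in \S3, we prove the analytic rigidity statements; in \S4, we combine them with equidistribution to prove Theorem 1.2; in \S5, we deduce Theorems 1.1 and 1.3 by specialization; and in \S6, we give examples.

\section{Dynamical Structures}

In this section, we recall what we need about Green functions (\S2.1), unstable manifolds (\S2.2), invariant subvarieties (\S2.3), and heights (\S2.4).

\subsection{Green Functions}

By \cite{fm}, an automorphism of H\'enon type is conjugate to a composition of H\'enon maps \((x,y)\mapsto(y,p(y)-\delta x)\), with \(\delta\neq0\) and \(\deg p\geq2\). We call such compositions and their inverses \emph{regular}; the two kinds are exchanged by swapping the coordinates. Our theorems are invariant under conjugation of the factors, so we consider only regular maps. The facts in this subsection can be found in \cite{bs}, \cite{fs}, and \cite{sib}.

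Let \(f\) be regular of degree \(d\). The functions
\[G^\pm=\lim_{m\to\infty}d^{-m}\log^+\|f^{\pm m}\|\]
are non-negative, plurisubharmonic, locally H\"older continuous, and pluriharmonic where they are positive. They satisfy \(G^\pm\circ f=d^{\pm1}G^\pm\), and
\[G=\max(G^+,G^-)=\log^+\|\cdot\|+O(1).\]
Put \(K^\pm=\{G^\pm=0\}\), \(K=K^+\cap K^-\), and \(T^\pm=dd^cG^\pm\). A compact subset of \(K^+\) has bounded forward orbit, and a compact subset of \(K^-\) has bounded backward orbit. The closure of \(K^\pm\) in \(\PP^2\) meets the line at infinity in the indeterminacy point \(I^\pm\) of \(f^{\pm1}\); these are the two coordinate directions. Every positive closed \((1,1)\)-current of finite mass supported on \(K^\pm\) is a multiple of \(T^\pm\). We add subscripts when several maps are present.

If \(C\) is an algebraic curve, then the closure of \(f^m(C)\) misses \(I^+\) for large \(m\). Whenever it does, the mass of \(T^+\wedge[C]\) is
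\begin{equation}\label{mass}
\deg^+(C)=d^{-m}\deg f^m(C)>0.
\end{equation}
The number \(\deg^-(C)>0\) is defined with \(f^{-1}\) in the same way. No algebraic curve is periodic. (See \cite{bs}, \S4.) Each iterate of \(f\) has finitely many fixed points. There are infinitely many periodic points, so they are Zariski dense.

For a holomorphic map \(\varphi\) from a plane domain to \(\C^2\), the measure \(\varphi^*T^+=dd^c(G^+\circ\varphi)\) has no atoms and is supported on the zero set of \(G^+\circ\varphi\). By the minimum principle, a zero of \(G^+\circ\varphi\) lies in the support unless \(G^+\circ\varphi\) vanishes near it.

\subsection{Unstable Manifolds}

The probability measure \(\mu=T^+\wedge T^-=(dd^cG)^2\) is invariant and ergodic, with Lyapunov exponents \(\chi^s<0<\chi^u\). We use the following results of Bedford, Lyubich, and Smillie.

\begin{theorem}[\cite{bls}, \S\S2--4 and \S8]\label{pesin}
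There is an invariant Borel set \(R\subseteq K\) of Oseledets regular points, with \(\mu(R)=1\), for which the following hold:
\begin{description}
\item[1)] For \(y\in R\), the unstable manifold \(W^u(y)\) is the image of an injective holomorphic immersion of \(\C\). For each \(\epsilon>0\) there is \(c>0\) such that, for all \(m\geq0\), \(W^u(f^{-m}(y))\) contains a graph of slope at most one over the disk of radius \(ce^{-\epsilon m}\) in its tangent line at \(f^{-m}(y)\).
\item[2)] The conditional measures of \(\mu\) on unstable manifolds are induced by \(T^+\). In particular, a Borel set is \(\mu\)-null if it is null for \(T^+\wedge[W^u(y)]\) for every \(y\in R\).
\item[3)] Every open set of positive \(\mu\)-measure contains a bidisk with a current \(\Sigma=\int[D_t]\,dP(t)\) such that \(\Sigma\leq T^-\) and \(\Sigma\wedge T^+\neq0\). Here the \(D_t\) form a Borel family of disjoint graphs contained in unstable manifolds.
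\end{description}
\end{theorem}

No non-zero tangent vector at a point of \(R\) has a bounded two-sided orbit. So, by the Cauchy estimates, no smooth curve germ at such a point lies in \(K\). Likewise, the germ of \(W^u(y)\) at \(y\in R\) does not lie in \(K^+\); so \(y\) is in the support of \(T^+\wedge[W^u(y)]\).

Saddle periodic points exist. Let \(p\) be a saddle fixed point with unstable multiplier \(\lambda\), and let \(\psi_p:\C\to W^u(p)\) be a parametrization with \(f(\psi_p(\zeta))=\psi_p(\lambda\zeta)\). Then \(\psi_p^*T^+\neq0\).

\begin{theorem}\label{saddle}
In this situation, the following hold:
\begin{description}
\item[1)] If \(\varphi\) is an embedded holomorphic disk with \(\varphi^*T^+\neq0\), then \(\varphi\) meets \(W^s(p)\) transversally at some parameter \(z_0\). For any such \(z_0\) there is \(c\neq0\) such that \(f^m(\varphi(z_0+c\lambda^{-m}\zeta))\) converges to \(\psi_p(\zeta)\) locally uniformly on \(\C\).
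\item[2)] The support of \(\psi_p^*T^+\) is not a real line through the origin.
\end{description}
\end{theorem}

For (1), see \cite{dl}, Lemma 5.1, and \cite{df}, Lemma 4.2; both statements are recalled in \cite{cd}, \S2. Statement (2) is \cite{cd}, Theorem C.

\subsection{Invariant Subvarieties}

The next statement is presumably known.

\begin{proposition}\label{inv}
Let \(f\) and \(g\) be regular, and let \(Y\neq\A^2\times\A^2\) be a subvariety that is invariant under \((f,g)\) and has two non-constant projections. Then \(Y\) is the graph of a polynomial automorphism \(\sigma\) with \(\sigma f=g\sigma\).
\end{proposition}

\emph{Proof:} There are no invariant curves, so both projections are dominant. If \(Y\) had dimension three, then its fiber over a general periodic point of \(f\) would contain a periodic curve for \(g\). So \(Y\) is a surface. The largest open subset of \(\A^2\) over which the first projection is finite and \'etale is non-empty and \(f\)-invariant. Its complement is therefore finite, so it is simply connected, and the projection has degree one. Thus \(Y\) is the graph of a rational map that is regular off a finite set, and hence polynomial. The same argument applies to the inverse map. \(\Box\)

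\subsection{Heights}

Let \(f\) be regular over a number field. The formulas of \S2.1 define a function \(G_v\) at every place \(v\). These functions give a semi-positive adelic metric on \(\mathcal O_{\PP^2}(1)\), and we denote the metrized bundle by \(\bar L_f\). Its height \(\hat h_f\) is non-negative, differs from the Weil height by a bounded function, and vanishes on \(\A^2(\Qb)\) exactly at the periodic points. (See \cite{kaw}, \cite{lee}, and \cite{df}, \S1.) Since \(G_v\circ f^m=\max(d^mG_v^+,d^{-m}G_v^-)\), we have, for \(m\geq0\),
\begin{equation}\label{height}
\hat h_f\circ f^{\pm m}\leq d^m\hat h_f\leq\hat h_f\circ f^m+\hat h_f\circ f^{-m}.
\end{equation}

A sequence of algebraic points on a variety is \emph{generic} if each proper closed subset contains only finitely many of its terms, and \emph{small} if its heights tend to zero. Condition (1) of Theorem 1.2 is equivalent to the existence of a generic small sequence in \(V\).

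\begin{theorem}[\cite{zh}, Theorem 1.10, and \cite{yuan}, Theorem 3.1]\label{equi}
Let \(Y\) be a projective variety of dimension \(r\) over a number field \(\mathbb K\subseteq\C\). Let \(\bar L\) be an ample line bundle on \(Y\) with a semi-positive adelic metric and a non-negative height. Let \(\ess(Y)\) be the infimum of the numbers \(c\) such that the points of height at most \(c\) are Zariski dense. Then
\[\ess(Y)\leq\frac{\bar L^{r+1}}{L^r}\leq(r+1)\ess(Y).\]
Moreover, the uniform probability measures on the Galois orbits over \(\mathbb K\) of the terms of any generic small sequence converge weakly to \(c_1(\bar L)^r/L^r\) on \(Y(\C)\).
\end{theorem}

In particular, the Galois orbits of a generic small sequence in \(\A^2\times\A^2\) for two regular maps \(f\) and \(g\) equidistribute to \(\mu_f\times\mu_g\).

\section{Local Symmetries}

In this section, all maps are regular over \(\C\), and no arithmetic is used. We show that a slice of \(T^+\) has no small symmetries (\S3.1), and we deduce that the slices at two independent random points are not conformally equivalent (\S3.2). In \S3.3, we put this in the form needed for \S4.

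\subsection{Symmetries of a Slice}

\begin{proposition}\label{levin}
Let \(\varphi:\Omega\to\C^2\) be an injective holomorphic immersion of a plane domain, let \(\rho=\varphi^*T^+\), and let \(\Omega'\Subset\Omega\) be a disk with \(\rho(\Omega')>0\). Suppose that holomorphic maps \(\tau_k:\Omega'\to\Omega\) converge locally uniformly to the identity, and that \(\tau_k^*\rho=\kappa_k\rho\) on \(\Omega'\) for constants \(\kappa_k>0\). Then \(\tau_k\) is the identity for all large \(k\).
\end{proposition}

\emph{Proof:} Since \(G^+\) is continuous, \(\tau_k^*\rho\to\rho\); so \(\kappa_k\to1\). Replace \(f\) by an iterate with a saddle fixed point \(p\), and take \(z_0\in\Omega'\) and \(c\) as in Theorem \ref{saddle}. Put \(u=G^+\circ\psi_p\) and
\[u_m(\zeta)=d^mG^+(\varphi(z_0+c\lambda^{-m}\zeta)),\qquad
\tau_{k,m}(\zeta)=\frac{\tau_k(z_0+c\lambda^{-m}\zeta)-z_0}{c\lambda^{-m}}.\]
Then \(u_m\to u\) locally uniformly, \(u(\lambda\zeta)=d\,u(\zeta)\), and
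\begin{equation}\label{zoom}
dd^c(u_m\circ\tau_{k,m})=\kappa_k\,dd^cu_m.
\end{equation}
Since \(dd^cu\neq0\), the point \(z_0\) lies in the support of \(\rho\).

We first show that \(\tau_k(z_0)=z_0\) for all large \(k\). If not, then along a subsequence we can choose \(m_k\to\infty\) with \(1\leq|\tau_{k,m_k}(0)|\leq|\lambda|\). Along a further subsequence, \(\tau_{k,m_k}\) converges to a non-trivial translation, which preserves \(dd^cu\) by (\ref{zoom}). The group of translations preserving \(dd^cu\) is closed and stable under multiplication by \(\lambda^{-1}\). So it contains a real line, which we may take to be \(\R\).

The support \(J\) of \(dd^cu\) is then a union of horizontal lines. It satisfies \(\lambda J=J\), and so it contains \(0\). As \(u\) vanishes on \(J\), we have \(J\neq\C\), which forces \(\lambda\) to be real. Suppose that \(J\) contains a line at height \(t\neq0\). Then it contains the lines at heights \(\lambda^{2j}t\) for all integers \(j\). The non-negative subharmonic function \(u\) has polynomial growth, so by the Phragm\'en--Lindel\"of principle it vanishes between these lines. It then vanishes on an open half-plane that meets \(J\), which is absurd. So \(J=\R\), contrary to Theorem \ref{saddle}(2).

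Thus \(\tau_k\) fixes \(z_0\) for large \(k\), and \(\lambda_k=\tau_k'(z_0)\) tends to one. Letting \(m\to\infty\) in (\ref{zoom}) shows that \(\zeta\mapsto\lambda_k\zeta\) pulls \(dd^cu\) back to \(\kappa_k\,dd^cu\). We apply the first part of the proof to these linear maps, with \(\psi_p\) in place of \(\varphi\), on a disk that meets \(J\) and avoids \(0\). For large \(k\) they fix a non-zero point. So \(\lambda_k=1\), and then \(\kappa_k=1\).

Suppose that such a \(\tau_k\) is not the identity. By the Leau--Fatou flower theorem, each point near \(z_0\), other than \(z_0\), has a neighborhood whose forward or backward images are pairwise disjoint and stay near \(z_0\). These images have equal measure, so the neighborhood is \(\rho\)-null. Since \(\rho\) has no atoms, \(z_0\) is not in its support, a contradiction. \(\Box\)

\subsection{Similar Pairs}

\begin{proposition}\label{germ}
Let \(y\in R\), and let \(\varphi:(\C,0)\to(\C^2,y)\) be a holomorphic germ with image in \(K^-\). Then \(\varphi\) maps into the germ of \(W^u(y)\) at \(y\).
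\end{proposition}

\emph{Proof:} The maps \(\varphi_m=f^{-m}\circ\varphi\) are uniformly bounded, and hence uniformly Lipschitz, on a fixed disk. Given \(\epsilon>0\), choose unitary coordinates \((\xi,w)\) centered at \(f^{-m}(y)\) in which the graph from Theorem \ref{pesin}(1) is \(w=\gamma_m(\xi)\). The functions
\[E_m=(w-\gamma_m(\xi))\circ\varphi_m\]
are holomorphic and uniformly bounded on disks of radius \(c'e^{-\epsilon m}\). Suppose that \(E_0\) vanishes to finite order \(\ell\) at \(0\). Then so does each \(E_m\). Its leading coefficient is that of \(E_0\) multiplied by the derivative of \(f^{-m}\) on the normal line to \(W^u(y)\) at \(y\). This derivative has modulus \(e^{m|\chi^s|+o(m)}\), while the Cauchy estimates bound the coefficient by a multiple of \(e^{\epsilon\ell m}\). For \(\epsilon<|\chi^s|/\ell\) this is impossible. So \(E_0=0\). \(\Box\)

Given \(f\) and \(g\), call a pair \((y,y')\in\C^2\times\C^2\) \emph{similar} if there are non-constant holomorphic germs \(\varphi\) and \(\varphi'\) at \(0\), with images in \(K_f^-\) and \(K_g^-\) respectively, such that
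\[\varphi(0)=y,\qquad\varphi'(0)=y',\qquad(\varphi')^*T_g^+=\kappa\,\varphi^*T_f^+\]
for some constant \(\kappa>0\). (In \(\varphi'\), the prime is a label and not a derivative.)

\begin{proposition}\label{null}
Every Borel set of similar pairs is null for \(\mu_f\times\mu_g\).
\end{proposition}

\emph{Proof:} Suppose not. By Fubini's theorem, there are a point \(y'\in R_g\) and a Borel set \(A\subseteq R_f\) of positive measure such that \((y,y')\) is similar for all \(y\in A\). By Theorem \ref{pesin}(2), some unstable manifold contains uncountably many points of \(A\). Let \(\psi:\C\to\C^2\) parametrize it, and put \(\rho=\psi^*T_f^+\). Let \(\rho'\) be the corresponding measure for a parametrization of \(W^u(y')\) that sends \(0\) to \(y'\); so \(0\) is in the support of \(\rho'\).

By Proposition \ref{germ}, for uncountably many \(z\in\C\) there are non-constant germs \(a_z:(\C,0)\to(\C,z)\) and \(b_z:(\C,0)\to(\C,0)\) such that \(a_z^*\rho=\kappa_zb_z^*\rho'\), with \(\kappa_z>0\). After a change of the source coordinate, \(b_z(\zeta)=\zeta^q\). We pass to an uncountable subfamily in which \(q\) is constant, the \(\kappa_z\) lie in a compact subset of \((0,\infty)\), and the \(a_z\) are defined, are uniformly bounded, and satisfy this identity on a common disk. Let \(\rho''\neq0\) be the pull-back of \(\rho'\) to that disk by \(\zeta\mapsto\zeta^q\).

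Choose distinct \(z_k\) such that \(a_{z_k}\to a\) locally uniformly and \(\kappa_{z_k}\to\kappa\). Then \(a^*\rho=\kappa\rho''\), so \(a\) is not constant. Since \(\rho''\) has no atoms, \(a\) is invertible near some point of its support. With this local inverse, the maps \(\tau_k=a_{z_k}\circ a^{-1}\) satisfy the hypotheses of Proposition \ref{levin}. So \(a_{z_k}=a\) for all large \(k\). But the values \(a_{z_k}(0)=z_k\) are distinct. \(\Box\)

\subsection{From Matched Disks to Similar Pairs}

Let \(\nu\) be a probability measure on \(\C^2\times\C^2\). We say that \(\nu\) \emph{carries matched disks} for \((f,g)\) if there is a measurable family of holomorphic disks \((\varphi_t,\varphi_t')\) in \(\C^2\times\C^2\), indexed by a finite measure space \((\mathcal T,P)\), with the following two properties. First, \(\rho_t'=(\varphi'_t)^*T_g^+\) is absolutely continuous with respect to \(\rho_t=\varphi_t^*T_f^+\) for almost every \(t\). Second, for some constant \(C\),
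\[0\neq\int(\varphi_t,\varphi_t')_*\rho_t'\,dP(t)\leq C\nu.\]
Write \(d\) and \(d'\) for the degrees of \(f\) and \(g\). For \(m\geq0\), put
\[m'=\lfloor m\log d/\log d'\rfloor,\qquad F_m=(f^m,g^{m'}).\]

\begin{proposition}\label{matched}
Suppose that \(\nu\) carries matched disks for \((f,g)\). Then there is a set \(M\subseteq\mathbb N\) of positive upper density such that \((F_m)_*\nu\) does not converge to \(\mu_f\times\mu_g\) along any sequence tending to infinity in \(M\).
\end{proposition}

\emph{Proof:} The letters \(c\) and \(C\), with or without subscripts, denote positive constants that depend only on \(f\), \(g\), and the family. We restrict to a subdisk, rescale, and shrink \(\mathcal T\), so that the maps are defined and uniformly bounded on \(D(0,4)\) and \(\int\rho'_t(D(0,1))\,dP>0\). Let \(\eta\) be the finite measure \(d\rho_t(z)\,dP(t)\) on \(\mathcal T\times D(0,1)\), and put
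\[a_k=a_k(t,z)=\rho_t(D(z,2^{-k})),\qquad k\geq0.\]
Let \(\kappa=\kappa(t,z)\) be the density of \(\rho_t'\) with respect to \(\rho_t\) at \(z\). By the differentiation theorem for Radon measures and Egorov's theorem, there is a set \(E\) with \(\eta(E)>0\) on which all \(a_k\) are positive, \(a_0\geq c\), \(c\leq\kappa\leq C\), and
\begin{equation}\label{leb}
a_k^{-1}\,|\rho_t'-\kappa\rho_t|(D(z,2^{-k}))\to0\quad\text{uniformly as }k\to\infty.
\end{equation}
For \((t,z)\in E\), the point \(z\) is in the supports of \(\rho_t\) and \(\rho'_t\). So \(G_f^+\circ\varphi_t\) and \(G_g^+\circ\varphi_t'\) vanish at \(z\). Jensen's formula and H\"older continuity then give \(a_k\leq C2^{-2\theta k}\) on \(E\), for some \(\theta>0\).

\emph{Step 1: selection of scales.} This step is a variant of the Pliss lemma. Put \(q_k=a_{k-1}/a_k\). Tile the plane by squares \(Q\) of side \(2^{-k-1}\), and let \(Q^*\) be the \(2^{1-k}\)-neighborhood of \(Q\). For \(z\in Q\), we have \(a_k\geq\rho_t(Q)\) and \(a_{k-1}\leq\rho_t(Q^*)\). The sets \(Q^*\) have bounded overlap, so \(\int_Eq_k\,d\eta\leq C\) for all \(k\geq1\). Hence, for each \(N\), the inequality
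\begin{equation}\label{avg}
q_1+\dots+q_N\leq C_1N
\end{equation}
holds on a subset of \(E\) of measure at least \(\eta(E)/2\).

Take \(N\) large, and fix a point of this subset. Put \(b_k=2^{\theta k}a_k\) and \(B_k=\max_{j\geq k}b_j\); so \(B_0\geq c\) and \(B_N\leq C2^{-\theta N}\). Call \(k\) a record if \(b_k=B_k\). If \(k\) is a record, then \(B_k/B_{k+1}\leq q_{k+1}\); otherwise \(B_k=B_{k+1}\). So the sum of \(\log q_{k+1}\) over the records \(k<N\) is at least \(cN\). Since \(\log q\leq\sqrt q\), the Cauchy--Schwarz inequality and (\ref{avg}) show that there are at least \(5c_1N\) such records, for some \(c_1>0\).

Discard the records with \(k\leq c_1N\) and those with \(\max(q_{k-1},q_k)>C_1/c_1\). By (\ref{avg}), at least \(c_1N\) remain. A record \(k\) satisfies \(a_j\leq2^{-\theta(j-k)}a_k\) for all \(j\geq k\). So each remaining record satisfies
\begin{equation}\label{good}
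\sum\nolimits_{j\geq k-2}a_j\leq C_2a_k.
\end{equation}
Attach to it the integer \(m\geq0\) with \(d^{-m-1}<a_k\leq d^{-m}\). The geometric decay after a record shows that each \(m\) arises a bounded number of times. Also \(m\leq C_3N\), by (\ref{avg}) and \(a_0\geq c\); so \(k\geq c_2m\).

Let \(E_m\) be the set of points of \(E\) for which some \(k\geq\max(2,c_2m)\) satisfies (\ref{good}) and \(d^{-m-1}<a_k\leq d^{-m}\). We have shown that \(\sum_{m\leq C_3N}\eta(E_m)\geq cN\) for all large \(N\). Thus, for some \(\delta>0\), the set
\[M=\{m\mid\eta(E_m)\geq\delta\}\]
has positive upper density.

\emph{Step 2: limit disks.} Let \(m\) be large, and let \((t,z)\in E_m\), with scale \(k\). For \(|\zeta|<2\), put
\[\varphi(\zeta)=f^m(\varphi_t(z+2^{-k}\zeta)),\qquad\varphi'(\zeta)=g^{m'}(\varphi_t'(z+2^{-k}\zeta)).\]
On a disk, a non-negative subharmonic function is at most three times its mean on the concentric circle of twice the radius. So Jensen's formula and (\ref{good}) give
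\[G_f^+\circ\varphi\leq3d^m\sum\nolimits_{j\geq k-2}a_j\leq3C_2.\]
By (\ref{leb}), the same argument bounds \(G_g^+\circ\varphi'\). Moreover, \(G_f^-\circ\varphi\) and \(G_g^-\circ\varphi'\) tend to zero uniformly as \(m\to\infty\). So all of these disks lie in a fixed compact set, and their limits lie in \(K_f^-\times K_g^-\).

The measure \(\varphi^*T_f^+\) gives mass at least \(1/d\) to the unit disk. By (\ref{leb}) and (\ref{good}), the total variation of
\[(\varphi')^*T_g^+-\kappa\,(d')^{m'}d^{-m}\,\varphi^*T_f^+\]
tends to zero, and the coefficient stays in a compact subset of \((0,\infty)\). So in any limit as \(m\to\infty\) the two measures are proportional and non-zero. In particular, both limit maps are non-constant, and every limit of centers \((\varphi(0),\varphi'(0))\) is a similar pair.

\emph{Step 3: conclusion.} For \(m\in M\), let \(\eta_m\) be the image of \(\eta|_{E_m}\) under the map to centers. It has mass at least \(\delta\), and for large \(m\) it is supported in a fixed compact set. Since \(\kappa\geq c\) on \(E\), we have \(\eta_m\leq C(F_m)_*\nu\). If \((F_m)_*\nu\to\mu_f\times\mu_g\) along a sequence in \(M\), then a subsequence of the \(\eta_m\) converges to a non-zero measure bounded by \(C\mu_f\times\mu_g\). By Step 2, its support consists of similar pairs. This contradicts Proposition \ref{null}. \(\Box\)

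\section{Small Points}

In this section, we prove Theorem 1.2; the proof is in \S4.3. All maps and subvarieties are defined over a number field \(\mathbb K\subseteq\C\), and Galois orbits are taken over \(\mathbb K\). We write \(T_i^\pm\) for the Green currents of \(f_i\), and also for their pull-backs to a product.

\subsection{From Small Points to a Single Measure}

\begin{proposition}\label{single}
Let \(V\subseteq(\A^2)^n\) be a subvariety of dimension \(r\geq1\) with a generic small sequence. Then the Galois orbits of the sequence equidistribute to a probability measure \(\nu\) on \(V(\C)\) that charges no proper subvariety. Every wedge product on \(V\) of \(r\) currents chosen from the \(T_i^\pm\) is a non-negative multiple of \(\nu\).
\end{proposition}

\emph{Proof:} Choose indices \(i_1,\dots,i_r\) and integers \(m_1,\dots,m_r\). Embed \(V\) in \((\PP^2)^{n+r}\) by
\[y\mapsto(y_1,\dots,y_n,f_{i_1}^{m_1}(y_{i_1}),\dots,f_{i_r}^{m_r}(y_{i_r})),\]
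and give each factor the bundle \(\bar L_{f_i}\) of the corresponding map. Let \(\Theta_1,\dots,\Theta_{n+r}\) be the curvature currents on the closure of the image. By (\ref{height}), the sequence is small for every combination of these bundles with positive integer weights \(a_j\). By Theorem \ref{equi}, its Galois orbits equidistribute to the normalization of \((\sum a_j\Theta_j)^r\).

The local potentials are continuous, so this measure charges neither the boundary nor any proper subvariety. It is therefore a probability measure \(\nu\) on \(V(\C)\). Being the limit of the Galois orbits, it does not depend on any of the choices. Comparing coefficients in the \(a_j\) shows that \(\Theta_{n+1}\wedge\dots\wedge\Theta_{n+r}\) is a multiple of \(\nu\). Finally, \(d^{-|m|}G\circ f^m\) converges locally uniformly to \(G^\pm\) as \(m\to\pm\infty\), and wedge products are continuous under locally uniform convergence of potentials. \(\Box\)

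\subsection{From Matched Disks to Links}

\begin{proposition}\label{link}
Let \(f\) and \(g\) be regular, and let \(W\subseteq\A^2\times\A^2\) be a subvariety with two non-constant projections. Suppose that the Galois orbits of a generic small sequence in \(W\) equidistribute to a probability measure \(\nu\) that carries matched disks for \((f,g)\). Then \(W\) lies in the graph of a polynomial automorphism \(\sigma\) such that \(\sigma f^a\sigma^{-1}=g^b\) for some \(a,b\geq1\).
\end{proposition}

\emph{Proof:} Let \(M\) be given by Proposition \ref{matched}. We claim that some proper closed subset of \(\A^2\times\A^2\) contains \(F_m(W)\) for all large \(m\in M\). Otherwise, list the hypersurfaces over \(\Qb\) as \(Y_1,Y_2,\dots\), and choose \(m_k\in M\) with \(m_k\geq k\) and \(F_{m_k}(W)\not\subseteq Y_1\cup\dots\cup Y_k\). Let \(x_k\) be the image under \(F_{m_k}\) of a term far out in the given sequence. We can arrange that \(x_k\notin Y_1\cup\dots\cup Y_k\), that \(\hat h(x_k)\leq1/k\), and that the measure on the Galois orbit of \(x_k\) is within \(1/k\) of \((F_{m_k})_*\nu\) in a metric for weak convergence. Then \((x_k)\) is generic and small in \(\A^2\times\A^2\). So \((F_{m_k})_*\nu\to\mu_f\times\mu_g\), contrary to the choice of \(M\).

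We now use a Noetherian recurrence argument, as in \cite{bgt}. Let \(Y\) be minimal among the proper closed subsets for which
\[M_Y=\{m\mid F_m(W)\subseteq Y\}\]
has positive upper density. Then \(Y\) is irreducible. By the pigeonhole principle, there are arbitrarily large \(a\) such that \(M_Y\cap(M_Y-a)\) has positive upper density. Fix one with \(a'\geq1\). The difference \((m+a)'-m'\) is always \(a'\) or \(a'+1\), so it takes a constant value \(b\geq1\) on a subset of this intersection of positive upper density. For \(m\) in that subset,
\[F_m(W)\subseteq Y\cap(f^a,g^b)^{-1}(Y).\]
By minimality, \(Y\) is invariant under \((f^a,g^b)\). By Proposition \ref{inv}, it is the graph of an automorphism \(\sigma_0\) with \(\sigma_0f^a=g^b\sigma_0\). Take \(\sigma=g^{-m'}\sigma_0f^m\) for any \(m\in M_Y\). \(\Box\)

\subsection{From Links to Special Subvarieties}

\emph{Proof of Theorem 1.2:} Periodic points are Zariski dense in a special subvariety, so (2) implies (1). We prove the converse by induction on \(n\). For a set \(I\) of indices, let \(V_I\) be the closure of the projection of \(V\) to the factors in \(I\). Each \(V_I\) satisfies (1).

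Suppose that \(V_{\{i,j\}}\) lies in the graph of a link from \(f_i\) to \(f_j\) for some \(i\neq j\). The image of \(V\) under the projection forgetting the \(j\)-th factor is special by induction, and therefore so is \(V\). We may thus assume that there is no such pair.

Put \(X_i=V_{\{i\}}\) if this is a point or a mirror, and put \(X_i=\A^2\) otherwise. A point that occurs here has height zero, so it is periodic. It suffices to show that \(V=\prod X_i\). Suppose not, and replace \(V\) by \(V_I\) for a minimal \(I\) such that \(V_I\neq\prod_{i\in I}X_i\). (Compare the reduction to hypersurfaces in \cite{gny}.) Now no \(X_i\) is a point, and \(V\) dominates \(\prod_{j\neq i}X_j\) for each \(i\). So the codimension \(c\) of \(V\) in \(\prod X_i\) satisfies \(1\leq c\leq\min\dim X_i\). If \(n=1\), then \(c=1\) and \(X_1=\A^2\).

Let \(\nu\) be given by Proposition \ref{single}. In each case below, \(B\) is a product of some of the \(X_i\), possibly a point, and \(V_b\) is the fiber of \(V\) over \(b\in B\). Let \(\mu_B\) be the product of the measures \(T_i^+\wedge T_i^-\) on the plane factors and \(T_i^+\wedge[X_i]\) on the curve factors of \(B\). It is non-zero and charges no proper subvariety. We work on the Zariski open subset of \(V\) where \(V\to B\) is a submersion between smooth varieties. There the product of currents defining \(\mu_B\) pulls back to \(\int[V_b]\,d\mu_B(b)\). So, for any product \(\Theta\) of \(\dim V-\dim B\) Green currents, Proposition \ref{single} gives a constant \(\gamma(\Theta)\geq0\) with
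\begin{equation}\label{slice}
\int\Theta\wedge[V_b]\,d\mu_B(b)=\gamma(\Theta)\,\nu.
\end{equation}
If \(\gamma(\Theta)>0\) and \(\Theta'\) is another such product, then uniqueness of disintegration gives
\begin{equation}\label{fiber}
\Theta'\wedge[V_b]=\frac{\gamma(\Theta')}{\gamma(\Theta)}\,\Theta\wedge[V_b]\quad\text{for }\mu_B\text{-almost every }b.
\end{equation}

\emph{Case 1: \(c=1\) and some factor, say \(X_1\), is a plane.} Take \(B=\prod_{i\geq2}X_i\). A general fiber is a curve in \(X_1\), so \(\gamma(T_1^+)\) and \(\gamma(T_1^-)\) are positive by (\ref{mass}). Near a point of the support of \(\nu\), the fibers form a holomorphic family of disks. By (\ref{slice}) and (\ref{fiber}), the image of \(\nu\) under \(y\mapsto(y_1,y_1)\) carries matched disks for \((f_1,f_1^{-1})\).

Proposition \ref{link}, applied to the diagonal copy of \(V_{\{1\}}\), gives an automorphism \(\sigma\) that fixes \(V_{\{1\}}\) pointwise and satisfies \(\sigma f_1^a\sigma^{-1}=f_1^{-b}\), with \(a,b\geq1\). Comparing dynamical degrees gives \(a=b\). Since \(\sigma\) is not the identity, \(V_{\{1\}}\) is a curve. The map \(\sigma^2\) commutes with \(f_1^a\), so it fixes pointwise the infinitely many curves \(f_1^{aj}(V_{\{1\}})\), and hence is the identity. Thus \(V_{\{1\}}\) is a mirror, which contradicts \(X_1=\A^2\).

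\emph{Case 2: \(c=1\) and every \(X_i\) is a curve.} Take \(B=\prod_{i\geq3}X_i\). A general fiber is a curve that dominates both \(X_1\) and \(X_2\), so \(\gamma(T_1^+)\) and \(\gamma(T_2^+)\) are positive. As in Case 1, the image of \(\nu\) under \(y\mapsto(y_1,y_2)\) carries matched disks for \((f_1,f_2)\). By Proposition \ref{link}, \(V_{\{1,2\}}\) lies in the graph of a link, contrary to our assumption.

\emph{Case 3: \(c=2\).} Every \(X_i\) is a plane. Take \(B=\prod_{i\geq3}X_i\); so \(V\) is generically finite over both \(X_1\times B\) and \(X_2\times B\), and \(\gamma(T_1^-\wedge T_1^+)>0\). Near a suitable point of the support of \(\nu\), \(V\) has the form
\[\{(y,h_b(y),b)\mid y\in U,\ b\in U'\},\]
where each \(h_b\) is a local biholomorphism. In these coordinates, \(\nu\) is a positive multiple of \(\mu_{f_1}\times\mu_B\); so \(U\) and \(U'\) have positive measure. Put \(v_b^\pm=G_2^\pm\circ h_b\). By (\ref{fiber}), there are constants \(\alpha_\pm\geq0\) such that
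\[T_1^-\wedge dd^cv_b^\pm=\alpha_\pm\mu_{f_1}\]
on \(U\), for almost every \(b\in U'\). Take \(\Sigma=\int[D_t]\,dP(t)\) in \(U\) as in Theorem \ref{pesin}(3). Then
\begin{equation}\label{dom}
\int dd^c(v_b^\pm|_{D_t})\,dP(t)=\Sigma\wedge dd^cv_b^\pm\leq\alpha_\pm\mu_{f_1}.
\end{equation}

Fix such a \(b\) and a sign. Let \(N\subseteq\bigcup D_t\) be the Borel set of points at which the upper derivative of \(dd^c(v_b^\pm|_{D_t})\) with respect to \(T_1^+\wedge[D_t]\) is infinite. On each \(D_t\), it carries the singular part of the first measure and is null for the second. An unstable manifold meets only countably many of the \(D_t\), so \(\mu_{f_1}(N)=0\) by Theorem \ref{pesin}(2). By (\ref{dom}), \(dd^c(v_b^\pm|_{D_t})\) is therefore absolutely continuous with respect to \(T_1^+\wedge[D_t]\) for almost every \(t\).

It remains to see that these measures are not all zero. By Theorem \ref{equi}, \(\nu\) projects to \(\mu_{f_2}\) on \(X_2\). So \(h_b(y)\in R_{f_2}\) for \((\mu_{f_1}\times\mu_B)\)-almost every \((y,b)\), and hence almost everywhere for the non-zero measure \((\Sigma\wedge T_1^+)\times\mu_B\). At such a point, with \(y\in D_t\), both functions \(v_b^\pm\) vanish, and the germ of \(h_b(D_t)\) is not contained in \(K_{f_2}\). So one of the two functions is not harmonic on \(D_t\).

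Thus, for one choice of sign, \(dd^c(v_b^\pm|_{D_t})\neq0\) for a set of pairs \((t,b)\) of positive measure. By (\ref{dom}), the graphs of the \(h_b\) over the \(D_t\) are then matched disks for \((f_1,f_2^{\pm1})\), carried by the image of \(\nu\) in \(X_1\times X_2\). By Proposition \ref{link}, \(V_{\{1,2\}}\) lies in the graph of a link, which is again a contradiction. \(\Box\)

\section{Specialization}

In this section, we pass from \(\Qb\) to \(\C\). It is not clear that Zariski density of periodic points survives specialization, but we show in \S5.1 that it yields density of small points, which suffices. We bound links in \S5.2, and we prove Theorems 1.1 and 1.3 in \S5.3.

\subsection{From Periodic Points to Small Points}

Let \(S\) be a smooth affine variety over \(\Qb\) of dimension \(e\geq1\). Let \(F_s=(f_{1,s},\dots,f_{n,s})\) be a family over \(S\) of compositions of H\'enon maps, with invertible leading coefficients and Jacobians, and let \(d_i\) be the degree of \(f_{i,s}\). Let \(V_s\subseteq(\A^2)^n\) be a family of \(r\)-dimensional subvarieties whose closures in \((\PP^2)^n\) form a flat family with integral fibers. The following argument adapts an idea from Moriwaki's work on heights over finitely generated fields \cite{mor}.

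\begin{proposition}\label{spec}
Suppose that periodic points are Zariski dense in the geometric generic fiber of this family. Then, after \(S\) is replaced by a dense open subset, \(V_s\) satisfies condition (1) of Theorem 1.2 for every \(s\in S(\Qb)\).
\end{proposition}

\emph{Proof:} Shrink \(S\) so that it has an \'etale map \(t=(t_1,\dots,t_e)\) to \(\A^e\). Each coefficient of the H\'enon factors satisfies a polynomial equation over \(\Qb[t]\), and we shrink \(S\) further so that the leading coefficients of these equations do not vanish. Fix \(s\), and translate \(t\) so that \(t(s)=0\).

Let \(S^\circ\) be the Zariski dense set of points at which every \(t_j\) is a root of unity. The coefficients of the H\'enon factors have bounded height on \(S^\circ\). A periodic orbit solves a cyclic system \(x_{j+1}+\delta_jx_{j-1}=p_j(x_j)\); considering the largest \(|x_j|_v\) at each place \(v\) bounds its height in terms of the coefficients. So the periodic points of \(F_{s'}\), for \(s'\in S^\circ\), have uniformly bounded Weil height. Those that lie on the \(V_{s'}\) are Zariski dense in the total space \(\mathcal V\) of the family. Indeed, each periodic point of the generic fiber spreads out to a subvariety of \(\mathcal V\) that is generically finite over \(S\).

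For \(m\geq1\), the formula
\[\Phi_m(y)=\big([1:f_i^m(y_i):f_i^{-m}(y_i)]\big)_{1\leq i\leq n}\]
defines a morphism \((\PP^2)^n\to(\PP^4)^n\) for each parameter, because \(I^+\neq I^-\). It is injective on \((\A^2)^n\), and it pulls \(L=\mathcal O(1,\dots,1)\) back to \(\mathcal O(d_1^m,\dots,d_n^m)\). Let \(W\) be the closure of \(\Phi_m(V_s)\), and let \(\mathcal W\) be the closure of the image of \(\mathcal V\) under \((\Phi_m,t)\) in \((\PP^4)^n\times(\PP^1)^e\). Let \(H_j\) be \(\mathcal O(1)\) on the \(j\)-th line. By flatness, the degree of \(\Phi_m(V_{s'})\) does not depend on \(s'\); so
\[L^rH_1\cdots H_e\cdot\mathcal W\leq\deg(t)\,(L^r\cdot W).\]

Give \(L\) and the \(H_j\) their Weil metrics; all arithmetic intersection numbers of these bundles on subvarieties are non-negative. The variety \(\mathcal W\) has a Zariski dense set of points with \(H_j\)-heights zero and \(L\)-height at most a constant \(C\) that is independent of \(m\). Apply Theorem \ref{equi} to \(\bar L+N(\bar H_1+\dots+\bar H_e)\) and let \(N\to\infty\). The terms of order \(N^e\) give
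\[\bar L^{r+1}\bar H_1\cdots\bar H_e\cdot\mathcal W\leq(r+1)C\,(L^rH_1\cdots H_e\cdot\mathcal W).\]

Let \(S_j\) be the component through \(s\) of \(\{t_1=\dots=t_j=0\}\), and let \(\mathcal W_j\) be the closure of the image of \(\mathcal V|_{S_j}\). Then \(\mathcal W_0=\mathcal W\), \(\mathcal W_e=W\times\{0\}\), and \(\mathcal W_j\) is a component of the zero divisor of \(t_j\) on \(\mathcal W_{j-1}\). As a section of \(H_j\), \(t_j\) has norm at most one at every place. So the induction formula for arithmetic intersection numbers gives
\[\bar L^{r+1}\cdot W\leq\bar L^{r+1}\bar H_1\cdots\bar H_e\cdot\mathcal W.\]

These three inequalities and Theorem \ref{equi} give \(\ess(W)\leq(r+1)C\deg(t)\). By (\ref{height}), \(V_s\) has a Zariski dense set of points with \(\hat h\leq C'2^{-m}\), where \(C'\) is independent of \(m\). \(\Box\)

\subsection{Bounds for Links}

\begin{proposition}\label{bound}
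Let \(\sigma\) be a link between regular maps \(f\) and \(g\). Then \(\sigma f^a\sigma^{-1}=g^b\) for some non-zero \(a\) and \(b\) that are bounded in terms of the degrees of \(f\) and \(g\). Moreover, for any curve \(C\),
\[\deg\sigma\leq\frac{\max_\pm\deg_g^\pm(\sigma(C))}{\min_\pm\deg_f^\pm(C)}.\]
\end{proposition}

\emph{Proof:} After inverting \(f\) or \(g\) if necessary, \(f\) is a composition of H\'enon maps and the exponents of the link are positive. Then \(\sigma(K_f^\pm)=K_g^\pm\), so \(\sigma^*T_g^\pm=\beta_\pm T_f^\pm\) for constants \(\beta_\pm>0\). A pluriharmonic function of logarithmic growth is constant; so
\begin{equation}\label{green}
G_g^\pm\circ\sigma=\beta_\pm G_f^\pm.
\end{equation}
Thus \(\deg\sigma\leq\max\beta_\pm\), and \(\beta_\pm=\deg_g^\pm(\sigma(C))/\deg_f^\pm(C)\).

Let \(\Gamma\) be the group of polynomial automorphisms that preserve \(G_f^+\) and \(G_f^-\). Its elements are affine and fix \(I^\pm\), so their linear parts have the form \(\mathrm{diag}(u,v)\). The linear part determines the element, because \(\Gamma\) preserves the compact set \(K\). The map \(f\) normalizes \(\Gamma\); suppose that conjugation by \(f\) sends \((u,v)\) to \((u_1,v_1)\). Comparing Jacobians and the top-degree terms of \(f\) and \(f^{-1}\) gives
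\[u_1v_1=uv,\qquad v_1=v^d,\qquad u=u_1^d,\]
where \(d=\deg f\). So \(u^{d-1}=v^{d(d-1)}\), and symmetrically \(v^{d-1}=u^{d(d-1)}\). Thus \(u\) and \(v\) have order dividing \((d-1)(d^2-1)\), and \(|\Gamma|\leq d^6\).

The degrees of \(f\) and \(g\) are multiplicatively dependent; let \(a_0\) and \(b_0\) be the least positive integers with \((\deg f)^{a_0}=(\deg g)^{b_0}\). The automorphisms satisfying (\ref{green}) form the coset \(\sigma\Gamma\), which is permuted by \(\tau\mapsto g^{b_0}\tau f^{-a_0}\). So \(\sigma f^{ja_0}\sigma^{-1}=g^{jb_0}\) for some \(j\) with \(1\leq j\leq d^6\). \(\Box\)

\subsection{Proofs of Theorems}

\emph{Proof of Theorem 1.1:} We have already noted that (2) implies (1). Assume (1). A factor on which \(V\) is constant contributes a periodic point and can be discarded. If the data are defined over \(\Qb\), then Theorem 1.2 applies. Otherwise, we realize \((F,V)\) as the fiber at a complex point, generic over \(\Qb\), of a family as in \S5.1. By Proposition \ref{spec} and Theorem 1.2, we may assume that \(V_s\) is special for every \(s\in S(\Qb)\).

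Shrink \(S\) so that the closures of the projections of \(V_s\) to one or two factors are the specializations of those of \(V\), with the same dimensions and degrees. By (\ref{mass}), we may also assume that \(\deg^\pm\) is independent of \(s\) for each projection to a single factor that is a curve.

Consider the links in a description of \(V_s\) as a special subvariety, including the involutions that define its mirrors. A link in a block with \(Z=\A^2\) has bounded degree, because its graph is a projection of \(V_s\). The other links have bounded degree by Proposition \ref{bound}, which also bounds all of the exponents. So there is an \(N\) such that every \(V_s\) is special by means of links with degrees and exponents at most \(N\) in absolute value, and with no \(Z\) a point. By Chevalley's theorem, this condition on \(s\) is constructible over \(\Qb\). It holds on all of \(S(\Qb)\), so it holds on all of \(S(\C)\). In particular, \(V\) is special. \(\Box\)

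\emph{Proof of Theorem 1.3:} Each of (1) and (2) gives infinitely many common periodic points. Conversely, suppose that there are infinitely many. The closure of the corresponding subset of the diagonal has a component \(V\) of positive dimension, which is special for \((f,g)\) by Theorem 1.1. Such a subvariety of the diagonal is not a product. So \(V=\{(y,\sigma(y))\mid y\in Z\}\) for a link \(\sigma\), and \(\sigma\) fixes \(Z\) pointwise. If \(Z=\A^2\), then (1) holds; if \(Z\) is a mirror, then (2) holds. \(\Box\)

\section{Examples of Products}

\emph{Products with no links and no mirrors.} A map with a mirror has a root of unity as its Jacobian, and linked maps have multiplicatively dependent dynamical degrees. Let \(f_i(x,y)=(y,y^{p_i}-2x)\), where \(p_1,\dots,p_n\) are distinct primes. By Theorem 1.1, every subvariety with Zariski dense periodic points is a product of periodic points and planes.

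\emph{Common periodic points without a common iterate.} Let \(f(x,y)=(y,y^2-x)\). The involution \((x,y)\mapsto(y,x)\) conjugates \(f\) to \(f^{-1}\), so the line \(x=y\) is a mirror. The shear \(\sigma(x,y)=(2x-y,x)\) fixes this line pointwise. So \(f\) and \(g=\sigma f\sigma^{-1}\) have infinitely many common periodic points. If they had a common iterate, then \(\sigma\) would preserve the set of periodic points of \(f\). This set is bounded and Zariski dense, while every point off the line has an unbounded orbit under \(\sigma\). So there is no common iterate, and alternative (2) cannot be removed from Theorem 1.3.

\end{document}
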